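# Spatial shifts and recoil in collisions of deep and shallow dark solitons of deformed non-linear Schrödinger models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, with proof, the outcome of the collision between a stable dark soliton, black or gray, and a shallow soliton in deformed non-linear Schrödinger (NLS) models. The small parameter is $\varepsilon=1/\gamma=\sqrt{1-v^2/v_s^2}$, where $v$ is the velocity of the shallow soliton and $v_s$ is the sound speed. The deep soliton is displaced by $\Delta_1\varepsilon+O(\varepsilon^3)$ and the shallow one by a finite distance. A sound pulse of amplitude $\varepsilon^3$ is reflected, and the velocity of the deep soliton changes at order $\varepsilon^5$. All four leading coefficients are explicit, and the description holds well beyond the collision time. In the cubic-quintic model the recoil never vanishes, and the shift differs from the one proposed by Blas and Zambrano.

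## 1 Introduction

Two dark solitons of the integrable NLS equation leave a collision with their original velocities and with exactly known displacements [1]. For other non-linearities no two-soliton formula is available. One then wants to know how far the solitons move, whether their velocities change, and what is radiated.

Blas and Zambrano [2] addressed the first question for a black soliton hit by a shallow one. They projected a superposition of the two waves onto the translation mode and obtained the shift at first order in $1/(v\gamma)$. Their integrals diverge and are made finite by a choice of constant phases. In the cubic-quintic model the resulting coefficient tends to $3/2$ as the quintic coupling tends to zero, whereas the exact cubic value is $1$. They found no velocity change at this order and left higher orders for future work.

Much is understood about a dark soliton in a weak, slowly varying wave. The need to match the core to an outer region is explained in [3]. Schecter, Gangardt and Kamenev [4] treat the core as a point scatterer described by its particle number and phase jump, and Ivanov and Kamchatnov [5] give Hamilton equations for it in the cubic case. Takahashi [6] computed the low-frequency reflection coefficient of the linearized equation for a general non-linearity. Friction caused by reflected phonons is studied in [4, 7]. These ideas guide our first two orders, and the coefficient $R$ below is, up to normalization, the reflection amplitude of [4, 6]. These works are formal or linear.

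On the rigorous side, collisions of a large and a small soliton have been described by Martel and Merle for generalized KdV equations [8], and by Perelman for bright NLS solitons [9]. Holmer and Malik justify effective dynamics for one gray soliton in a slowly varying field [10]. We know of no corresponding description of a collision of dark solitons in a non-integrable NLS model.

Here we give one. As in [8], we build an accurate approximate solution and then estimate its error. The outer waves are kept at every order, so no divergent integral appears. The recoil is extracted from the conservation laws, which avoids computing the fifth-order terms.

Section 2 describes the solitons. Section 3 states the theorem and constructs the expansion. Section 4 treats examples, section 5 completes the proof, and section 6 discusses its scope. The appendices contain two lemmas on the linearized operator and the cubic-quintic integrals.

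## 2 Deformed NLS models and their solitary waves

Consider $i\psi_t+\frac12\psi_{xx}-f'(|\psi|^2)\psi=0$, with $f$ smooth on $[0,\infty)$, on a background with $v_s^2=|\psi_0|^2f''(|\psi_0|^2)>0$. Divide $\psi$ by the background wave, and measure $x$ and $t$ in units of $1/v_s$ and $1/v_s^2$. The equation becomes

$$\mathcal N(\psi):=i\psi_t+\tfrac12\psi_{xx}-g(|\psi|^2)\psi=0,\qquad g(1)=0,\quad g'(1)=1, \tag{2.1}$$

with $g(r)=[f'(|\psi_0|^2r)-f'(|\psi_0|^2)]/v_s^2$. The sound speed is now $1$.

We write $z\cdot z'=\mathrm{Re}(z\bar z')$, denote the integral of this product by $(\,,\,)$, and denote the $L^2$ norm by $\|\ \|$. Also $T_\pm=\max(\pm T,0)$ and $\langle T\rangle=(1+T^2)^{1/2}$. The positive constants $C,m,\mu$ are independent of $\varepsilon$ and may change from line to line.

### 2.1 Deep and shallow solitons

A soliton $e^{-ig(\rho)t}U(x-wt)$ on a background of density $\rho$ satisfies

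$$\tfrac12U''-iwU'+\big(g(\rho)-g(|U|^2)\big)U=0. \tag{2.2}$$

With $r=|U|^2$ and $F_\rho(r)=\int_\rho^r(g-g(\rho))$, the first integrals are

$$(iU)\cdot U'=w(r-\rho),\qquad r'^2=W(r):=8rF_\rho(r)-4w^2(r-\rho)^2. \tag{2.3}$$

Fix the velocity $c$ of the deep soliton and assume:

**(H1)** $|c|<1$, and for $(w,\rho)=(c,1)$ the function $W$ has a simple zero $r_0\in[0,1)$ and is positive on $(r_0,1)$.

The zero persists for $(w,\rho)$ near $(c,1)$. Define $U_{w,\rho}$ by $U(0)=i\zeta$ and $U'(0)=w(\rho-\zeta^2)/\zeta$, where $\zeta^2=r_0(w,\rho)$. Near a black soliton, $r_0=w^2\rho^2/(2F_\rho(0))+O(w^4)$, and we take $\zeta/w>0$. The family is therefore smooth, also across $w=0$.

Since $r=\rho$ is a saddle of $r''=W'(r)/2$, the difference $U-\sqrt\rho\,e^{i\theta_\pm}$ decays exponentially as $y\to\pm\infty$, together with all its derivatives in $y,w,\rho$. The particle number, phase jump, momentum and energy are

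$$N=\int(r-\rho)\,dy,\quad \Phi=\theta_+-\theta_-,\quad P=wN-\rho\Phi,\quad E=\int\big(\tfrac12|U'|^2+F_\rho(r)\big)dy .$$

For $w\ne0$, take $\Phi=w\int(1-\rho/r)\,dy$. The action $L=E-wP=\int_{r_0}^\rho\sqrt W\,dr/(2r)$ then has derivatives $L_w=-P$ and $L_\rho=w\Phi-g'(\rho)N$, as in [4]. Hence

$$E_w=wP_w,\qquad wN_\rho-\rho\Phi_\rho=g'(\rho)N_w-w\Phi_w . \tag{2.4}$$

These identities extend to $w=0$ by continuity.

From now on $U$, $N$, $\Phi$ and their parameter derivatives are evaluated at $(c,1)$. We also assume:

**(H2)** $P_w=N+cN_w-\Phi_w<0$.

**(H3)** $\Gamma:=3+g''(1)\neq0$.

Condition (H2) is the standard stability criterion [11, 12]. Condition (H3) provides the shallow solitons. Indeed, for $\rho=1$ and $w=v=\sqrt{1-\varepsilon^2}$ one has $W(1+n)=4n^2(\varepsilon^2+\Gamma n/3+O(n^2))$. After rescaling, this gives a soliton

$$S(x)=\sqrt{1+\varepsilon^2\nu(\varepsilon x)}\;e^{i\varepsilon\sigma(\varepsilon x)},\qquad \sigma(\xi)=-\int_\xi^\infty\frac{v\nu}{1+\varepsilon^2\nu}.$$

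Here $\nu$ is even, exponentially decaying and smooth in $\varepsilon^2$. Its limit is

$$\nu_0(\xi)=-\frac3\Gamma\,\mathrm{sech}^2\xi .$$

This soliton is dark for $\Gamma>0$ and antidark for $\Gamma<0$.

### 2.2 The linearized operator

Let

$$H\eta=-\tfrac12\eta''+ic\eta'+g(|U|^2)\eta+2g'(|U|^2)(U\cdot\eta)U .$$

The symmetries and the parameter derivatives of (2.2) give

$$HU'=H(iU)=0,\quad HU_w=-iU',\quad HU_\rho=U,\quad H(iyU)=-iU'-cU. \tag{2.5}$$

Differentiating $\int(iU)\cdot U'=wN$ in the parameters and using (2.4), we find

$$2(iU_w,U')=P_w,\qquad 2(iU_\rho,U')=N_w-c\Phi_w,\qquad -2(yU,U')=N. \tag{2.6}$$

The last identity is an integration by parts.

Let $\mathcal P$ consist of the smooth functions that equal a polynomial at each end of the line, up to an error that decays exponentially with all derivatives. The next two lemmas are proved in appendix A.

**Lemma 1.** *If $h\in\mathcal P$ and $(h,U')=0$, then $HY=h$ has a solution in $\mathcal P$. The polynomial solutions of the limiting homogeneous equation at $\pm\infty$ are the real combinations of $ie^{i\theta_\pm}$ and $(iy+c/2)e^{i\theta_\pm}$.*

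We fix a linear choice $Y=H^{-1}h$.

**Lemma 2.** *With $k_0=2/|P_w|$, one has $(H\eta,\eta)+k_0(iU',\eta)^2\ge0$ for all $\eta\in H^1$.*

## 3 Perturbative expansion for the collision

Set

$$\kappa=-\frac{N+N_w-c\Phi_w}{P_w},\qquad D=\partial_\rho+\kappa\,\partial_w,\qquad q=\frac{1-c}{1+c},$$

and define

$$\Delta_1=\frac6\Gamma\,\frac{N_w+\Phi_w}{P_w},\qquad \Delta_2=-\tfrac12D(N+\Phi),\qquad R=\tfrac12D(N-\Phi). \tag{3.1}$$

By (2.4),

$$1+\kappa=-(1-c)\frac{N_w+\Phi_w}{P_w},\qquad R=\frac{1-c}2\Big[N_\rho+\Phi_w+\frac{\Phi_w^2-N_w^2}{P_w}\Big]. \tag{3.2}$$

**Theorem.** *Assume (H1)–(H3). There are $\delta,\mu>0$ such that, for all small $\varepsilon$, equation (2.1) has a unique solution on $-\infty<t\le\varepsilon^{-1-\delta}$ for which $\psi-U(x-ct)S(x-vt)$ is continuous in $H^1$ and is $O(e^{\mu\varepsilon t})$ in that norm as $t\to-\infty$.*

*For $\varepsilon^{-1}\log^2\varepsilon\le t\le\varepsilon^{-1-\delta}$ this solution has the following properties.*

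*(a) There are real functions $X(t),\vartheta(t)$ and constants $\Delta,c_+$ such that*

$$\psi=e^{i\vartheta}U_{c_+,1}(x-X)+O(\varepsilon^{11/2})\quad\text{for }|x-X|\le\varepsilon^{-\delta},$$

$$X=c_+t+\Delta+O(\varepsilon^{9/2}),\qquad \frac{dX}{dt}=c_++O(\varepsilon^{11/2}).$$

*(b) The shift and the new velocity are*

$$\Delta=\Delta_1\varepsilon+O(\varepsilon^3),\qquad c_+=c+\frac{96\,R^2}{5\,\Gamma^2(1+c)P_w}\,\varepsilon^5 . \tag{3.3}$$

*(c) Uniformly in $x$,*

$$|\psi|^2=|U_{c_+,1}(x-X)|^2+|S(x-vt-\Delta_2)|^2-1-\varepsilon^3Rq\,\nu_0'\big(q\varepsilon(x+t)\big)+O(\varepsilon^{7/2}).$$

In the original units the shift is $\Delta_1/(v\gamma)+O(\gamma^{-3})$. Since $P_w<0$, the recoil is opposite to the motion of the incoming shallow soliton.

In this section we construct an approximate solution $\Psi$ with properties (a)–(c). Section 5 shows that $\|\psi-\Psi\|_{H^1}\le\varepsilon^7$.

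### 3.1 Outer and inner series

Put $T=\varepsilon t$ and $\xi=\varepsilon x$, and let a dot denote $d/dT$. The deep soliton stays near the line $\xi=cT$. We work on the half-planes $\Omega^\pm=\{\pm(\xi-cT)\ge-1\}$, and write $[\phi]=\phi^+-\phi^-$ for the jump on the line. Two classes of smooth functions are needed:

- $\mathcal T$ consists of the functions of $T$ whose derivatives of every order $\geq 0$ are $O((1+T_+)^me^{-\mu T_-})$.
- $\mathcal D^\pm$ consists of the functions on $\Omega^\pm$ whose derivatives of every order $\geq 0$ are $O((1+T_+)^me^{-\mu(\pm\xi-T)_+})$.

The constants $m,\mu$ may depend on the function and on the derivative. On $\Omega^\pm$,

$$|T|+|\xi|\le C\big(1+T_++(\pm\xi-T)_+\big). \tag{3.4}$$

Thus $\mathcal D^\pm$ is stable under multiplication by powers of $T$, and its traces on the line belong to $\mathcal T$.

**Lemma 3.** *Given $h^\pm\in\mathcal D^\pm$ and $j_0,j_1\in\mathcal T$, there are unique $\phi^\pm\in\mathcal D^\pm$ with $(\partial_T^2-\partial_\xi^2)\phi^\pm=h^\pm$, $[\phi]=j_0$ and $[\phi_\xi]=j_1$.*

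*Proof.* On $\Omega^+$, integrate first along $\xi+T=\text{const}$ from $T=-\infty$, and then along $\xi-T=\text{const}$ from the line. Both paths stay in $\Omega^+$. By (3.4), both integrations preserve $\mathcal D^+$. Treat $\Omega^-$ symmetrically.

The homogeneous solutions in $\mathcal D^\pm$ are outgoing waves $o_\pm(\xi\mp T)$. The condition on $[\phi_\xi]$ and the derivative of the condition on $[\phi]$ prescribe $o_+'-o_-'$ and $(c-1)o_+'-(c+1)o_-'$ on the line. This system is invertible. Integration from $T=-\infty$ determines $o_\pm$ in the required classes. ∎

**Outer series.** On $\Omega^\pm$ take $\Psi^\pm=\sqrt{\rho^\pm}e^{i\varphi^\pm}$, with

$$\varphi^\pm=\varepsilon\sigma(\xi-vT)+\sum_{k\ge2}\varepsilon^k\varphi_k^\pm,\qquad \rho^\pm=1+\varepsilon^2\nu(\xi-vT)+\sum_{k\ge2}\varepsilon^{k+1}\rho_k^\pm .$$

The shallow soliton is kept exactly. Equation (2.1) reads

$$\rho_T+\varepsilon(\rho\varphi_\xi)_\xi=0,\qquad \varepsilon\varphi_T+\tfrac12\varepsilon^2\varphi_\xi^2+g(\rho)=\varepsilon^2\frac{(\sqrt\rho)_{\xi\xi}}{2\sqrt\rho}. \tag{3.5}$$

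Subtracting the equations for $S$ and expanding in $\varepsilon$ gives

$$\partial_T\rho_k+\partial_\xi^2\varphi_k=\partial_\xi G_k,\qquad \partial_T\varphi_k+\rho_k=\tilde G_k . \tag{3.6}$$

The sources are polynomials without constant term in $\rho_j$, $\partial_\xi\varphi_j$ and their derivatives, for $2\le j\le k-2$. Their coefficients come from $S$ and grow at most polynomially in $T$. So the sources lie in $\mathcal D^\pm$ whenever the earlier terms do, and they vanish for $k=2,3$. Eliminating $\rho_k$ gives a wave equation of the kind in Lemma 3.

**Inner series.** Put $y=x-ct-a(T)$ and $\psi=e^{i\theta(T)}Y(y,T)$, with

$$Y=U+\sum_{k\ge2}\varepsilon^kY_k,\qquad \theta=\sum_{k\ge1}\varepsilon^k\theta_k,\qquad a=\sum_{k\ge1}\varepsilon^ka_k .$$

Each $Y_k$ will be a finite sum of functions in $\mathcal P$ with coefficients in $\mathcal T$. The equation is

$$i\varepsilon Y_T-\varepsilon\dot\theta Y-i(c+\varepsilon\dot a)Y_y+\tfrac12Y_{yy}-g(|Y|^2)Y=0. \tag{3.7}$$

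With $Y_1=0$, its order $\varepsilon^{k+1}$ is

$$HY_{k+1}=-\dot\theta_kU-i\dot a_kU'+i\partial_TY_k+\Pi_{k+1}.$$

Assign the order $j\ge2$ to $Y_j$, $\partial_yY_j$, $\dot\theta_{j-1}$ and $\dot a_{j-1}$. Then $\Pi_{k+1}$ is a sum of products of at least two such factors, of total order $k+1$. In particular $\Pi_2=\Pi_3=0$.

Both $U$ and $iU'$ are orthogonal to $U'$. If $i\partial_TY_k+\Pi_{k+1}$ is too, then (2.5) gives the solution

$$Y_{k+1}=u_k\,iyU+w_kU_w+n_kU_\rho+Y_{k+1}^\sharp,\qquad Y^\sharp_{k+1}=H^{-1}(i\partial_TY_k+\Pi_{k+1}), \tag{3.8}$$

provided that

$$\dot a_k=u_k+w_k,\qquad \dot\theta_k=cu_k-n_k. \tag{3.9}$$

By (2.6), the orthogonality needed at the next order is

$$N\dot u_k+P_w\dot w_k+(N_w-c\Phi_w)\dot n_k=-2\big(i\partial_TY^\sharp_{k+1}+\Pi_{k+2},\,U'\big). \tag{3.10}$$

The right side involves only parameters of index less than $k$.

**Matching.** Let $Y^\pm$ be the polynomial parts of $Y$ at $\pm\infty$. We require them to equal $e^{i(\theta_\pm-\theta)}\Psi^\pm$, Taylor expanded at $\xi=cT+\varepsilon(y+a)$.

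Both series solve (3.7) with coefficients polynomial in $y$. Their first non-zero difference would therefore solve the limiting homogeneous equation. By Lemma 1, they coincide as soon as their phases and phase gradients agree at $y=0$.

Let $\varphi_k^S$ be the coefficient of $\varepsilon^k$ in $\varepsilon\sigma(\xi-vT)$, and put $\varphi_1^\pm=0$. Comparing phases at order $\varepsilon^k$ and gradients at order $\varepsilon^{k+1}$ gives, on the line,

$$\varphi_k^S+\varphi_k^\pm=\theta_k+\alpha_k^\pm,\qquad \partial_\xi(\varphi_k^S+\varphi_k^\pm)=u_k+\beta_k^\pm . \tag{3.11}$$

The functions $\alpha_k^\pm,\beta_k^\pm\in\mathcal T$ depend only on earlier steps, because $U_w$ and $U_\rho$ have constant polynomial parts. They vanish for $k=1$.

Step $k$ of the construction is now determined:

1. Solve (3.6) by Lemma 3, with $[\varphi_k]=[\alpha_k]$ and $[\partial_\xi\varphi_k]=[\beta_k]$.
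2. Read $\theta_k$ and $u_k$ from (3.11), and $n_k$ from (3.9).
3. Obtain $w_k$ from (3.10), and then $a_k$ from (3.9), by integrating from $T=-\infty$.

All terms stay in their classes, so the construction continues to every order.

**The approximate solution.** Truncate the series at $k=13$. Let $\chi(y)$ be a smooth step, equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$. Set

$$\varphi=\chi\varphi^++(1-\chi)\varphi^-,\qquad M=\chi\sqrt{\rho^+}+(1-\chi)\sqrt{\rho^-},$$

$$\Psi=e^{i\varphi}V,\qquad V=MU(y)+Z .$$

Here $Z$ is the Taylor polynomial in $\varepsilon$, of degree $13$ and at fixed $(y,T)$, of $e^{i(\theta-\varphi)}Y-MU$. It starts at order $\varepsilon^2$. By the matching, its coefficients decay exponentially in $y$.

We restrict attention to $T\le\varepsilon^{-\delta}$ with $\delta$ small, and write

$$\mathcal N(\Psi)=U\big(\chi\mathcal N(\Psi^+)+(1-\chi)\mathcal N(\Psi^-)\big)+\mathcal G .$$

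By (3.6), the outer residuals are $O(\varepsilon^{14})$ with the weights of $\mathcal D^\pm$.

Every term of $\mathcal G$ either is supported in $|y|\le1$ or contains one of $U'$, $|U|^2-1$, $Z$ and their derivatives. Moreover, $\mathcal G$ vanishes when $\Psi^\pm=1$ and $a=Z=0$. Near the line, the deviations from that state are $O(e^{-\mu T_-})$. Hence the $\varepsilon$- and $y$-derivatives of $\mathcal G$ at fixed $T$ are $O((1+T_+)^me^{-\mu|y|-\mu T_-})$.

The Taylor coefficients of $\mathcal G$ vanish through order $13$, by (3.6) and (3.7). Taylor's formula now gives, for small $\delta$,

$$\|\mathcal N(\Psi)\|_{H^1}\le\varepsilon^{12}e^{-\mu T_-},\qquad T\le\varepsilon^{-\delta}. \tag{3.12}$$

By construction, $\Psi-U(x-ct)S(x-vt)$ is $O(e^{\mu T})$ in $H^1$ as $T\to-\infty$.

### 3.2 Spatial shifts and the reflected pulse

Let $A(T)=\nu_0((c-1)T)$ be the incoming wave seen by the deep soliton. Step 1 gives

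$$u_1=n_1=A,\qquad w_1=\kappa A,\qquad \dot a_1=(1+\kappa)A .$$

Since $\int A\,dT=-6/(\Gamma(1-c))$, equation (3.2) yields

$$a_1(+\infty)=\Delta_1 .$$

At step 2, the polynomial parts of $Y_2$ give $[\varphi_2]=(D\Phi)A$. The second jump follows from particle conservation. Equation (3.7) implies

$$\varepsilon\partial_T|Y|^2+\partial_yj(Y)=0,\qquad j(Y)=(iY)\cdot Y_y-(c+\varepsilon\dot a)|Y|^2,$$

and the same holds for $Y^\pm$. Subtracting and integrating over the half-lines gives

$$\big(j(Y^+)-j(Y^-)\big)_{y=0}=-\varepsilon\frac d{dT}\Big(\int_0^\infty(|Y|^2-|Y^+|^2)+\int_{-\infty}^0(|Y|^2-|Y^-|^2)\Big).$$

At order $\varepsilon^3$ this says $[\partial_\xi\varphi_2-c\rho_2]=-(DN)\dot A$. The outgoing waves with these two jumps are

$$\varphi_2^+=-\Delta_2\,\nu_0(\xi-T),\qquad \varphi_2^-=R\,\nu_0\big(q(\xi+T)\big),\qquad \rho_2^\pm=-\partial_T\varphi_2^\pm . \tag{3.13}$$

The first translates the shallow soliton by $\Delta_2$. The second is the reflected pulse.

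Next we show that the shift has no $\varepsilon^2$ term. The function $Y_3^\sharp$ is $\dot A$ times a fixed function. By (3.11) and (3.13), $u_2$ and $n_2$ are constant multiples of $\dot A$. Also, $\Pi_4$ is $A^2$ times a fixed function.

For constant $A$, the boosted soliton

$$e^{i\varepsilon^2Ay}\,U_{c+\varepsilon^2\kappa A,\;1+\varepsilon^2A}(y)$$

solves (3.7) exactly, with suitable constants $\dot\theta,\dot a$, and it has the same $\Pi_4$. Its equation at order $\varepsilon^4$ shows that $(\Pi_4,U')=0$. Therefore (3.10) makes $w_2$ a multiple of $\dot A$. Then $a_2$ is a multiple of $A$, and $a_2(+\infty)=0$.

### 3.3 The velocity change

Call a function of $T$ *transient* if it decays exponentially, with all its derivatives, as $T\to+\infty$.

**Lemma 4.** *For $k\le4$, the functions $u_k,n_k,\dot w_k$ and the coefficients of $Y_{k+1}^\sharp$ are transient.*

*Proof.* For $k=1,2$ this was just shown, and $w_1,w_2$ are transient as well. Every product in $\Pi_j$ with $j\le6$ contains a factor of order $2$ or $3$. These $\Pi_j$ are therefore transient.

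Take $k=3$, and then $k=4$. By induction $\partial_TY_k$ is transient, and hence so is $Y^\sharp_{k+1}$. Every term of $\alpha_k^\pm$ and $\beta_k^\pm$ has a transient factor, except for the term $w_{k-1}\partial_w\theta_\pm$ in $\alpha_k^\pm$. Thus $\dot\alpha_k^\pm$ and $\beta_k^\pm$ are transient.

The quantities $I_\pm=\rho_k\pm\partial_\xi\varphi_k$ satisfy

$$(\partial_T\pm\partial_\xi)I_\pm=\partial_\xi(G_k\pm\tilde G_k).$$

The sources vanish for $k=3$. For $k=4$, use (3.13). On $\Omega^+$, $G_4$ and $\tilde G_4$ are exponentially localized functions of $\xi-T$. On $\Omega^-$, each is a localized function of $\xi+T$ plus a function decaying exponentially in $|\xi|+|T|$.

Integrate from $T=-\infty$. Because the right side is a $\xi$-derivative, the localized travelling sources leave no constant tail. So $I_-$ on $\Omega^+$ and $I_+$ on $\Omega^-$ have transient traces.

The jump conditions make $[I_\pm]$ transient, so all four traces are transient. Equations (3.11), (3.9) and (3.10) finish the proof. ∎

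Set $c_*=c+\varepsilon^4w_3(+\infty)+\varepsilon^5w_4(+\infty)$, and let $\log^2\varepsilon\le T\le\varepsilon^{-\delta}$. Transient terms are then smaller than every power of $\varepsilon$.

Write $O(\varepsilon^{k-})$ for $O(\varepsilon^{k-C\delta})$, with $C$ independent of $\delta$. Lemma 4 and (3.8) give

$$\Psi=e^{i\theta}U_{c_*,1}(y)+O(\varepsilon^{6-})\quad\text{in }C^1(|y|\le\varepsilon^{-\delta}). \tag{3.14}$$

To find $c_*$, use the conserved combination of energy and momentum

$$\mathcal I(\psi)=\int\Big(\tfrac12|\psi_x|^2+F_1(|\psi|^2)-v\,(i\psi)\cdot\psi_x\Big)dx+v\arg\psi\Big|_{-\infty}^{+\infty}.$$

It is defined modulo $2\pi v$, which is harmless because we only compare nearby values. The limits of $\Psi$ at spatial infinity do not depend on time, and

$$\Big|\frac{d}{dt}\mathcal I(\Psi)\Big|\le C\|\mathcal N(\Psi)\|\,(\|\Psi_t\|+\|\Psi_x\|).$$

By (3.12), $\mathcal I(\Psi)=\mathcal I(U)+\mathcal I(S)+O(\varepsilon^{10})$.

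We evaluate the left side in three regions. Outside the core we use the density of $\mathcal I$ in the variables $\rho$ and $u=\varphi_x$, namely

$$\frac{\rho_x^2}{8\rho}+\tfrac12\rho u^2+F_1(\rho)-v(\rho-1)u .$$

- The core $|y|\le\varepsilon^{-\delta}$ contributes $\mathcal I(U_{c_*,1})+O(\varepsilon^{6-})$, by (3.14).
- On the right, $(\rho,u)$ differs from that of $S(x-vt-\Delta_2)$ by $O(\varepsilon^{7/2-})$ in $H^1$. Since $S$ is a critical point of $\mathcal I$, this region contributes $\mathcal I(S)+O(\varepsilon^{7-})$.
- On the left, $\rho-1$ and $-u$ both equal $\varepsilon^3\rho_2^-$, up to $O(\varepsilon^{7/2-})$ in $H^1$. Up to $O(\varepsilon^{6-})$, this region contributes

$$2\varepsilon^5\int(\rho_2^-)^2d\xi=2\varepsilon^5R^2q\int\nu_0'^2=\frac{96\,qR^2}{5\Gamma^2}\,\varepsilon^5 .$$

By (2.4), $\partial_w\mathcal I(U_{w,1})=(w-v)P_w$. The balance is therefore

$$(c-1)P_w\,(c_*-c)+\frac{96\,qR^2}{5\Gamma^2}\varepsilon^5=O(\varepsilon^{6-}).$$

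The numbers $w_k(+\infty)$ do not depend on $\varepsilon$. Hence $w_3(+\infty)=0$, and $c_*$ is the velocity $c_+$ in (3.3).

It follows that $a_3$ and $a_4-w_4(+\infty)T$ converge exponentially. Take $X=ct+a$, $\vartheta=\theta$ and

$$\Delta=\varepsilon\Delta_1+\varepsilon^3a_3(+\infty)+\varepsilon^4\lim_{T\to+\infty}\big(a_4-w_4(+\infty)T\big).$$

Choose $\delta$ so that all the losses $C\delta$ are at most $1/2$. Then (3.14) gives (a) and (b) for $\Psi$, and (3.13) gives (c).

## 4 Examples

For a black soliton the shift reduces to two convergent quadratures. At $w=0$ the profile is real, with $U'=\sqrt{2F_1(U^2)}$. Complex conjugation reverses $w$, so $N_w=0$ and $U_w=iz$ with $z$ real.

Differentiating the first relation in (2.3) gives $(z/U)'=1-U^{-2}$. The function $z/U$ is odd, has a simple pole at the origin, and tends to $\partial_w\theta_\pm$. Thus $\Phi_w$ is the finite part of $\int(1-U^{-2})\,dy$; compare the formula for $P_w$ in [12]. With $K(p)=(1-p^2)/\sqrt{2F_1(p^2)}$, we obtain

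$$|N|=\int_{-1}^1K\,dp,\qquad \Phi_w=2K(0)-\int_{-1}^1\frac{K(p)-K(0)}{p^2}\,dp,\qquad \Delta_1=-\frac6\Gamma\,\frac{\Phi_w}{|N|+\Phi_w}. \tag{4.1}$$

This replaces the regularized expression of [2]. In the rest of this section $s=\sqrt{1-c^2}$.

### 4.1 The integrable model

Here $g=r-1$, $\Gamma=3$, $N=-2\sqrt{\rho-w^2}$ and $\Phi=-2\arccos(w/\sqrt\rho)$. Thus $P_w=-4s$, $\kappa=-1/2$, and

$$\Delta_1=-\frac1{1-c},\qquad \Delta_2=\frac{1+c}{s},\qquad R=0 .$$

The exact shifts [1] of the deep and shallow solitons are, respectively,

$$\frac1{2s}\log\frac{1-cv-s\varepsilon}{1-cv+s\varepsilon},\qquad -\frac1{2\varepsilon}\log\frac{1-cv-s\varepsilon}{1-cv+s\varepsilon}.$$

Their expansions reproduce both coefficients and the absence of an $\varepsilon^2$ term in $\Delta$. No constant has been fitted.

### 4.2 The cubic-quintic model

Let $f'(I)=\beta I-\alpha I^2/2$ with $\alpha,\beta>0$ and $\lambda=\alpha|\psi_0|^2/\beta<3/4$, the range considered in [2]. Put

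$$\tau^2=\frac{\lambda}{3(1-\lambda)}\in(0,1),\qquad B=1+\tau^2,\qquad d=B^2-4\tau^2c^2 .$$

Then $g=(r-1)-\frac32\tau^2(r-1)^2$ and $\Gamma=3(1-\tau^2)$. Appendix B shows that the hypotheses hold for every $|c|<1$, with

$$|N|=\frac1\tau\arctan\frac{2\tau s}{1-\tau^2},\qquad P_w=-|N|-\frac{2Bs}d,$$

and that

$$\Delta_1=-\frac{4(1+c)(B-2\tau^2c)}{(1-\tau^2)\,s\,(2Bs+|N|d)},\qquad R\le-\frac{\tau^2s(1-c)}{B-2\tau^2c^2}<0. \tag{4.2}$$

So for every such coupling and every velocity $c$, the collision reflects a pulse and changes the velocity at exactly the order $\varepsilon^5$.

For the black soliton, in the original units,

$$\Delta x=-\frac1{v\gamma}\cdot\frac{2}{(1-\tau^2)\big[1+(1+\tau^2)\,\tau^{-1}\arctan\tau\big]}+O(\gamma^{-3}). \tag{4.3}$$

The coefficient of $-1/(v\gamma)$ is $1+2\lambda/9+O(\lambda^2)$ for small $\lambda$, and it is positive on the whole range. The coefficient in [2] starts at $3/2$ and changes sign near $\lambda=0.654$. The theorem rules out both features.

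## 5 Control of the error

We now construct the exact solution. Write $\psi=\Psi+e^{i\varphi}\eta(y,t)$. Then

$$i\eta_t=H(t)\eta+\Xi,$$

$$H(t)\eta=-\tfrac12\eta_{yy}+i\big(b\eta_y+\tfrac12b_y\eta\big)+p\eta+2g'(|V|^2)(V\cdot\eta)V .$$

Here $b=dX/dt-\varphi_x$ and $p=\varphi_t+\frac12\varphi_x^2+g(|V|^2)$, with $\varphi$ differentiated in the variables $(x,t)$. For $\|\eta\|_{H^1}\le1$, (3.12) gives

$$\|\Xi\|_{H^1}\le C\big(\|\eta\|_{H^1}^2+\varepsilon^{12}e^{-\mu T_-}\big). \tag{5.1}$$

The equation is locally well posed in $H^1$. The calculations below extend from smooth solutions to $H^1$ solutions by approximation.

### 5.1 An energy functional

Put

$$\ell=\frac{(1-|c|)\langle T\rangle}{4\varepsilon},\qquad \omega=\varepsilon\big(\langle T\rangle^{-1}+\varepsilon^{1/2}\big).$$

For $T\le\varepsilon^{-\delta}$ and small $\delta$, the coefficients satisfy two sets of bounds. In both, a time derivative at fixed $y$ gains a factor $\varepsilon$.

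**(i)** For $|y|\le2\ell$, the quantities $b-c$, $b_y$, $p-g(|U|^2)$ and $V-U$ are $O(\varepsilon^2\langle T\rangle^{-3})$. Indeed, in this region the shallow soliton and all terms of order $\varepsilon^2$ decay exponentially in $|T|$. The other terms are $O(\varepsilon^3(1+T_+)^me^{-\mu T_-})$.

**(ii)** For $\pm y\ge\ell$, one has $V=e^{i\theta_\pm}M$ up to errors that are smaller than every power of $\varepsilon/\langle T\rangle$. Also $b-c$ and $M-1$ are $O(\varepsilon^2)$, and $p=O(\varepsilon^4)$. The last bound holds because, by (3.5), $p=M_{xx}/(2M)$ up to the outer residual.

Let $Q(\eta)=(H(t)\eta,\eta)$. Choose cutoffs on the scale $\ell$ with $\chi_0^2+\chi_1^2=1$, where $\chi_0=1$ for $|y|\le\ell$ and $\chi_0=0$ for $|y|\ge2\ell$. Then

$$Q(\eta)=Q(\chi_0\eta)+Q(\chi_1\eta)+O(\ell^{-2})\|\eta\|^2 .$$

On each half-line write $\chi_1\eta=e^{i\theta_\pm}(\eta_1+i\eta_2)$ with $\eta_1,\eta_2$ real, and set

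$$|\eta|_{\rm far}^2=\|\eta_1'\|^2+\|\eta_2'\|^2+\|\eta_1\|^2 .$$

The limiting form is $\int(\frac12\eta_1'^2+\frac12\eta_2'^2-2c\eta_1\eta_2'+2\eta_1^2)$. It controls $|\eta|^2_{\rm far}$ because $|c|<1$. By (ii), for some $c_0>0$,

$$Q(\chi_1\eta)\ge c_0|\eta|_{\rm far}^2-C\varepsilon^4\|\eta\|^2 .$$

For the inner part, (i) shows that $Q(\chi_0\eta)$ differs from $(H\chi_0\eta,\chi_0\eta)$ by $O(\omega^2)\|\chi_0\eta\|_{H^1}^2$. Take a convex combination of Lemma 2 and the bound $(Hz,z)\ge\frac14\|z'\|^2-C\|z\|^2$, giving the latter the weight $C\omega^2$. This yields

$$Q(\chi_0\eta)+k_0(iU',\chi_0\eta)^2\ge-C\omega^2\|\eta\|^2 .$$

Set $h(\eta)=(iU',\eta)$. It differs from $(iU',\chi_0\eta)$ by $O(e^{-\mu\ell})\|\eta\|$. For a large fixed $\Lambda$ we conclude that

$$\mathcal E(\eta):=Q(\eta)+3k_0h^2+\Lambda\omega^2\|\eta\|^2\ \ge\ c_0|\eta|^2_{\rm far}+k_0h^2+\omega^2\|\eta\|^2 . \tag{5.2}$$

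Since also $\|\eta\|_{H^1}^2\le C(\mathcal E+\|\eta\|^2)$, we have

$$C^{-1}\omega^2\|\eta\|_{H^1}^2\le\mathcal E\le C\|\eta\|_{H^1}^2 .$$

We differentiate the three terms of $\mathcal E$, first with $\Xi=0$.

*The term $Q$.* Only the time dependence of its coefficients contributes. By (i) and (ii),

$$\Big|\frac{dQ}{dt}\Big|\le C\Big(\varepsilon^3\langle T\rangle^{-3}\|\eta\|_{H^1}^2+\varepsilon^3|\eta|_{\rm far}\big(\|\eta\|+|\eta|_{\rm far}\big)+\varepsilon^5\|\eta\|^2\Big)\le C\omega\mathcal E .$$

The last step uses $\omega\ge\varepsilon/\langle T\rangle$ and $\omega\ge\varepsilon^{3/2}$.

*The term $h^2$.* Since $HU'=0$,

$$\frac{dh}{dt}=-\big((H(t)-H)U',\eta\big)=O(\omega^2)\|\eta\| .$$

Hence $|dh^2/dt|\le C\omega\mathcal E$.

*The $L^2$ term.* One has $\frac d{dt}\|\eta\|^2=2(i\eta,H(t)\eta)$. Apply the Cauchy–Schwarz inequality for the positive form $\mathcal E$ to the pair $i\eta,\eta$. It gives

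$$|(i\eta,H(t)\eta)|\le C\mathcal E^{1/2}\|\eta\|_{H^1}\le C\omega^{-1}\mathcal E .$$

Together with $|d\omega/dt|\le\omega^2$, this bounds the derivative of $\omega^2\|\eta\|^2$ by $C\omega\mathcal E$.

The forcing adds at most $C\|\eta\|_{H^1}\|\Xi\|_{H^1}$. Altogether,

$$\frac d{dt}\mathcal E^{1/2}\le C\omega\,\mathcal E^{1/2}+C\omega^{-1}\|\Xi\|_{H^1}. \tag{5.3}$$

### 5.2 Existence and uniqueness

Between slow times $T'<T$, the amplification factor in (5.3) is at most

$$C\big(\langle T'\rangle\langle T\rangle\big)^Ce^{C\sqrt\varepsilon\,(T-T')}. \tag{5.4}$$

This grows more slowly than the residual decays as $T'\to-\infty$. A similar comparison is used for fast solitons in [13].

Let $\eta^{(n)}$ be the solution that vanishes at $t=-n$, and fix $\mu$ as in (5.1). As long as

$$\|\eta^{(n)}\|_{H^1}\le\varepsilon^7e^{-\mu T_-/2}, \tag{5.5}$$

the forcing is $O(\varepsilon^{12}e^{-\mu T_-})$. Integrating (5.3) costs two factors $\omega^{-1}\le\varepsilon^{-3/2}$ and one factor $\varepsilon^{-1}$. Thus

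$$\|\eta^{(n)}\|_{H^1}\le C\varepsilon^8(1+T_+)^Ce^{-\mu T_-/2}.$$

For small $\delta$ and $\varepsilon$ this improves (5.5). Hence $\eta^{(n)}$ exists and satisfies (5.5) up to $T=\varepsilon^{-\delta}$.

The difference of two solutions of size at most $\varepsilon^7$ satisfies (5.3) with a forcing bounded by $C\varepsilon^7$ times its $H^1$ norm. This forcing is absorbed in $C\omega\mathcal E^{1/2}$. By (5.4) and (5.5), the $\eta^{(n)}$ therefore converge in $H^1$, locally uniformly in time, to a solution satisfying (5.5).

The same estimate shows that two solutions that are $O(e^{\mu'T})$ as $T\to-\infty$, with $\mu'>0$ fixed, agree for very negative times. By local uniqueness they agree throughout.

Finally, $\|\psi-\Psi\|_{L^\infty}\le C\varepsilon^7$, so properties (a)–(c) pass from $\Psi$ to $\psi$. This proves the theorem. ∎

## 6 Discussions

At leading order, the outcome of the collision is fixed by $\Gamma$ and by the first derivatives of two functions of the deep soliton, its particle number and its phase jump. The shift is of first order in $1/\gamma$, as anticipated in [2], and its coefficient is given by (3.1). The velocity is unchanged through fourth order. At fifth order it changes by the amount required to balance the energy and momentum of the reflected pulse. The same formulas cover gray–gray collisions, which were only outlined in [2].

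The simulations reported in [2] were presented as support for a coefficient different from (4.3). We have run no simulations and do not explain that agreement. Formula (4.3) follows from the theorem and has the correct integrable limit.

The theorem describes the solution up to $t=\varepsilon^{-1-\delta}$, when the three outgoing waves are separated by many times their widths. It makes no claim about the limit $t\to+\infty$. The velocity $c$ is held fixed as $\varepsilon\to0$, and the degenerate cases $\Gamma=0$ and $P_w=0$ are excluded. In the second case the reflection of long waves is no longer small [6], so a different expansion would be needed.

## Appendix A. The linearized operator

**Proof of Lemma 1.** Writing $Y=e^{i\theta_\pm}(Y_1+iY_2)$, the limiting operator is

$$\big(-\tfrac12Y_1''-cY_2'+2Y_1,\ \ -\tfrac12Y_2''+cY_1'\big).$$

Its characteristic roots are $0,0,\pm2\sqrt{1-c^2}$. Its polynomial kernel is the one stated, and every polynomial source has a polynomial solution.

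On each half-line, subtract this polynomial solution. The remaining source decays exponentially, and the coefficients converge exponentially. Variation of constants and a contraction on a distant half-line then give an exponentially decaying solution. We obtain solutions $Y_R$ and $Y_L$ of $HY=h$ on the whole line, with the required behavior at $+\infty$ and $-\infty$ respectively.

The Green form

$$\mathcal W(Y)=\tfrac12(Y\cdot U''-Y'\cdot U')+c\,(iY)\cdot U'$$

satisfies $\mathcal W'=(HY)\cdot U'$. It is thus a non-zero linear functional on the four-dimensional space of homogeneous solutions.

It vanishes on the three solutions $U'$, $iU$ and $iyU-U_w+cU_\rho$, which lie in $\mathcal P$; such solutions also appear in [6]. They are independent, being respectively decaying, bounded without decay, and linearly growing. So they span the kernel of $\mathcal W$.

Finally, $\mathcal W(Y_R-Y_L)=-(h,U')=0$. Hence $Y_R-Y_L\in\mathcal P$, and therefore $Y_R\in\mathcal P$. ∎

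**Proof of Lemma 2.** We adapt the usual argument of [14]. We first show that $Q_0(\eta)=(H\eta,\eta)$ is non-negative on a subspace of codimension one.

Suppose that $U$ has no zero. For $\psi=ze^{i\phi}$, with $z>0$,

$$E-cP=\int\Big[\tfrac12z'^2+F_1(z^2)-\frac{c^2(z^2-1)^2}{2z^2}\Big]+\tfrac12\int z^2\Big(\phi'-c+\frac c{z^2}\Big)^2 .$$

The form $Q_0$ is the quadratic part of this functional at $U$. The second integral is non-negative and vanishes at $U$. The quadratic part of the first is a Sturm–Liouville form whose zero mode $|U|'$ has exactly one zero. It therefore has exactly one negative direction.

If $U$ vanishes, then $c=0$ and $U$ is real. The form splits into parts for $\mathrm{Re}\,\eta$ and $\mathrm{Im}\,\eta$. The first has the positive zero mode $U'$, so it is non-negative. The second equals $\frac12\int U^2((\mathrm{Im}\,\eta/U)')^2$ when $\mathrm{Im}\,\eta(0)=0$. This proves the claim in both cases.

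Now let $z_n=\chi_*(y/n)U_w$, where $\chi_*$ is a compactly supported cutoff equal to $1$ near the origin. Since $U_w$ is bounded, (2.5) and (2.6) give

$$Q_0(z_n)=\big(HU_w,\chi_*^2(y/n)U_w\big)+O(1/n)\longrightarrow P_w/2<0 .$$

By the claim, $Q_0$ is non-negative on the $Q_0$-orthogonal complement of $z_n$. For compactly supported $\eta$ and large $n$, it follows that

$$Q_0(\eta)\ge\frac{(Hz_n,\eta)^2}{Q_0(z_n)}=\frac{(iU',\eta)^2}{Q_0(z_n)} .$$

Let $n\to\infty$ and use density. ∎

## Appendix B. Cubic-quintic integrals

For the model of section 4.2,

$$W=4(r-\rho)^2\,\mathsf p(r),\qquad \mathsf p(r)=r(1+3\tau^2-2\tau^2\rho-\tau^2r)-w^2 .$$

At $(c,1)$ the polynomial $\mathsf p$ is strictly concave, with $\mathsf p(0)\le0<\mathsf p(1)$. So (H1) holds. Elementary integration gives, for $\rho$ near $1$,

$$N=-\int_{r_0}^\rho\frac{dr}{\sqrt{\mathsf p}}=-\frac1\tau\arctan\frac{2\tau\sqrt{\rho(1+3\tau^2-3\tau^2\rho)-w^2}}{1+3\tau^2-4\tau^2\rho}.$$

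At $\rho=1$, modulo $2\pi$,

$$\Phi=-w\int_{r_0}^1\frac{dr}{r\sqrt{\mathsf p}}=-\pi+\arg\big(B-2w^2+2iw\sqrt{1-w^2}\big).$$

Differentiating,

$$N_w=\frac{2(1-\tau^2)c}{sd},\qquad \Phi_w=\frac{2(B-2\tau^2c^2)}{sd},\qquad N_\rho=-\frac{(1-\tau^2)(1-3\tau^2)+8\tau^2s^2}{sd}.$$

It follows that

$$P_w=N-\frac{2Bs}d<0,\qquad \Phi_w\pm N_w=\frac{2(1\pm c)(B\mp2\tau^2c)}{sd}.$$

This proves (H2) and the formula for $\Delta_1$ in (4.2). With $z=4\tau^2c^2$, equation (3.2) becomes

$$\frac{2R}{1-c}=\frac{B(1-3\tau^2)+z}{sd}-\frac{4(B^2-\tau^2z)}{d\,(|N|d+2Bs)} .$$

The inequality $\arctan x\le x$ gives $|N|d+2Bs\le2s(2B-z)/(1-\tau^2)$. Also $B^2-\tau^2z>0$, and

$$2(1-\tau^2)(B^2-\tau^2z)-\big(B(1-3\tau^2)+z\big)(2B-z)=(4\tau^2-z)(B^2-z)=4\tau^2s^2d .$$

Therefore $2R/(1-c)\le-4\tau^2s/(2B-z)$, which is the bound in (4.2).
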